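\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ns}{\mathrm{ns}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}

\title{Integral Points on Cubic Hypersurfaces in Eleven Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $g\in\Z[x_1,\ldots,x_n]$ be a polynomial of degree three, with homogeneous cubic part $g_0$. This paper is concerned with the extent to which congruences govern the solubility of $g=0$ in integers. We use the terminology of Browning and Heath-Brown \cite{BHB}. Thus $g$ satisfies the \emph{Congruence Condition} if it has a zero modulo every prime power, and $s(g_0)\ge -1$ is the dimension of the singular locus of the hypersurface $g_0=0$ in $\PP^{n-1}$. The main theorem of \cite{BHB} states that the Congruence Condition guarantees infinitely many integer solutions when $g_0$ is non-degenerate and $n\ge 11+s(g_0)$. Our main result gives the best possible dependence on the singular locus.

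\begin{thm}\label{t1}
Let $g\in\Z[x_1,\ldots,x_n]$ be a cubic polynomial satisfying the Congruence Condition. If $g_0$ is non-degenerate and
\[
n\ge \max\{11,\ 6+s(g_0)\},
\]
then $g=0$ has infinitely many integer solutions.
\end{thm}

The number $6$ cannot be reduced, however large $n$ may be. To see this let $\theta=2\cos(2\pi/7)$, write $N$ for the norm from $\Q(\theta)$ to $\Q$, and consider
\begin{equation}\label{ex}
g=(7x_1+2)(x_4x_5+x_6^2+\cdots+x_n^2)-N(x_2+\theta x_3+\theta^2).
\end{equation}
Here $g_0$ is non-degenerate and $s(g_0)=n-5$. One finds a non-singular zero over $\Z_p$ by making $7x_1+2$ and $x_4$ units and solving for $x_5$. On the other hand $\Z[\theta]$ is the ring of integers of $\Q(\theta)$, so that no inert prime divides $x_2+\theta x_3+\theta^2$ when $x_2,x_3\in\Z$. Every divisor of the norm is therefore congruent to $0$ or $\pm1$ modulo $7$, and $g$ has no integer zero.

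Most other work on the problem is expressed in terms of the invariant $h(g_0)$, the least codimension of a rational subspace on which $g_0$ vanishes. Davenport and Lewis \cite{DL} proved that the Congruence Condition is sufficient when $h(g_0)\ge17$. This was lowered to $16$ by Pleasants \cite{Ple}, and to $14$ by Bernert \cite{Ber}. Watson \cite{Wat} treated the range $4\le h(g_0)\le n-3$ for $n\ge15$, and as observed in \cite{Ber} these results combine to cover $h(g_0)\ge4$ for $n\ge16$. Let $\ord(g_0)$, the \emph{order} of $g_0$, be the least number of linear forms in terms of which $g_0$ can be written.

\begin{thm}\label{t2}
Let $g\in\Z[x_1,\ldots,x_n]$ be a cubic polynomial satisfying the Congruence Condition. If
\[
h(g_0)\ge10,
\]
then $g=0$ has infinitely many integer solutions. The same is true if $h(g_0)\ge5$ and $\ord(g_0)\ge11$, or if $h(g_0)\ge4$ and $\ord(g_0)\ge15$.
\end{thm}

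The bound $h(g_0)\ge10$ is also best possible. Indeed, the form $f=N(\alpha)+2N(\beta)+4N(\gamma)$ on $\Z[\theta]^3\cong\Z^9$ has no non-trivial $2$-adic zero. If $b\in\Z^9$ is a non-singular zero of $f$ modulo $13$, then $g(x)=f(b+13x)$ satisfies the Congruence Condition, has $h(g_0)=9$, and has no integer zero. The example \eqref{ex} shows that the hypothesis $h(g_0)\ge4$ cannot be dropped from the last assertion.

Both theorems follow from Theorem \ref{t3} below, which determines exactly those forms $g_0$ of order at least $11$ for which strong approximation holds whatever the terms of lower degree may be. Two limitations should be mentioned. We obtain no asymptotic formula for the number of solutions. Moreover we have not been able to decide whether $11$ may be replaced by $10$ in Theorem \ref{t1}. The example just given rules out $9$, and \cite{BHB} covers $n=10$ when $g_0$ is non-singular, so the cases left open are those with $n=10$ and $0\le s(g_0)\le4$.

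Our argument is geometric. Its main external input is the recent theorem of Bonolis, Browning, Glas and Wang \cite{BBGW}, that a rational cubic form in at least ten variables has a non-trivial rational zero. (If one uses Heath-Brown's theorem \cite{HB} instead, the proof gives Theorems \ref{t1} and \ref{t3} with $15$ in place of $11$.) There are three steps. We first find a rational zero $z$ of $g$ which behaves correctly at finitely many given primes. We then construct linear sections of codimension two through $z$ which satisfy strong approximation. Finally we move along such sections so as to remove the primes from the denominator of $z$, one at a time. Certain special forms $g_0$ have to be treated separately, by a fibration into quadrics.

Several of the tools have a history. Fibrations into quadrics were applied to this problem by Watson \cite{Wat}; see also Colliot-Th\'el\`ene and Xu \cite{CTX}. The chord and tangent constructions go back to Segre and Manin \cite{Man}, and the use of conjugate tangent sections over a quadratic field is taken from Koll\'ar \cite{Kol}. Such constructions have been applied to weak approximation by Swarbrick Jones \cite{SJ} and, over function fields, by Tian \cite{Tia}. A passage from weak to strong approximation by means of subvarieties through a rational point occurs, for a different problem, in work of Zhang \cite{Zha}. The failure of \eqref{ex} is an instance of the integral Brauer--Manin obstruction.

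\begin{notat}
For a cubic form $f$ we write $f(a,b,c)$ for the symmetric trilinear form with $f(a,a,a)=f(a)$, and similarly for quadratic forms. The \emph{vertex} of $f$ is the space of $v$ with $f(v,\cdot,\cdot)=0$. Its codimension is $\ord(f)$, and $f$ is non-degenerate when the vertex is zero. We use the same letter for a vector space and its projectivization. The non-singular locus of $Z$ is $Z^{\ns}$, linear sections being understood as schemes.

Three local facts will be used without comment. A non-singular solution of a system of equations over a local field persists under small changes in the coefficients. The local points near a non-singular local point of a geometrically integral variety are Zariski dense. A quadratic form of rank at least $5$ over $\Q_p$ has a non-singular zero.
\end{notat}

\section{Strong approximation}

By a \emph{box} we mean a product $\cB=\prod_p\cB_p$ of open sets $\cB_p\subseteq\Q_p^n$, with $\cB_p=\Z_p^n$ for all but finitely many primes $p$. We say that $g\in\Q[x_1,\ldots,x_n]$ satisfies \emph{strong approximation} if it has a rational zero in $\cB$ whenever it has a non-singular zero in every $\cB_p$. This property is invariant under polynomial automorphisms of affine space over $\Q$, since they take boxes to boxes.

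We call a rational cubic form \emph{exceptional} if it can be written as
\begin{equation}\label{exc}
LQ+\kappa N_{K/\Q}(L_1+\theta L_2),
\end{equation}
where $K=\Q(\theta)$ is a cyclic cubic field, $\kappa\in\Q^*$, $Q$ is a rational quadratic form, and $L,L_1,L_2$ are rational linear forms. We allow $L_1,L_2$ to be dependent or zero, so that $LQ$ and $LQ+\kappa L_1^3$ are exceptional.

\begin{thm}\label{t3}
Let $g_0$ be a rational cubic form with $\ord(g_0)\ge11$. If $g_0$ is not exceptional, then every rational polynomial with cubic part $g_0$ satisfies strong approximation. If $g_0$ is exceptional, then some integral polynomial, with cubic part a non-zero multiple of $g_0$, has a non-singular zero over every $\Z_p$ but no zero over $\Z$.
\end{thm}

When a box is under discussion, $S$ will denote a finite set of primes containing those with $\cB_p\ne\Z_p^n$, together with all primes below a suitable bound depending on the data already fixed. A rational vector is $S$-integral if it is integral at every prime outside $S$. Such vectors are dense in $\prod_{p\in S}\Q_p^n$. Given $e_p\in\Q_p^*$ for $p\in S$, we can find an $S$-unit $e_0$ and a reduced residue class such that $e_0\ell$ is as close as we please to each $e_p$, for all primes $\ell$ in the class. This is how Dirichlet's theorem will be used.

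A polynomial is \emph{split} if it has an absolutely irreducible factor of multiplicity one defined over the ground field. A split polynomial over $\Q$ remains split modulo all large primes. A cubic polynomial over $\Q$ or $\F_p$ which is not split is a constant multiple either of the cube of a linear polynomial, or of a product of three conjugate linear polynomials. Together with the Lang--Weil estimate \cite{LW} this gives the following.

\begin{lem}\label{lw}
Let $p$ be large in terms of the number of variables. Then every split cubic polynomial over $\F_p$ has a non-singular zero. A cubic polynomial is split if its cubic part is split, and in particular if its cubic part has order at least $4$.
\end{lem}

We also need two classical results on quadratic forms.

\begin{lem}\label{quad}
Let $\Theta$ be a rational quadratic form.
\begin{enumerate}
\item[(i)] If $\Theta$ is indefinite and of rank at least $4$, then $\Theta-e$ satisfies strong approximation for every $e\in\Q$.
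\item[(ii)] Let $\Theta$ be positive definite in four variables. Suppose that $\cB_p$ is compact and does not contain $0$ for $p\in S$, and that for $p\notin S$ we have $p>2$, $\cB_p=\Z_p^4$ and $\Theta$ unimodular. Then every sufficiently large $e\in\Q$ which lies in $\Theta(\cB_p)$ for all $p$ is the value of $\Theta$ at a rational vector in $\cB$.
\end{enumerate}
\end{lem}

For $e\ne0$, part (i) is the theorem of Eichler and Kneser; see \cite[Chapter 9, Theorem 1.5]{Cas}. For $e=0$, the Hasse principle and weak approximation give an integer zero $v$ having a $p$-adic multiple in $\cB_p$ for each $p\in S$, and we multiply $v$ by a suitable $S$-integer. Part (ii) is Kloosterman's theorem with congruence conditions, for which see Malyshev \cite{Mal} or \cite[Chapter 11]{Cas}.

\begin{lem}\label{lin}
Let $A_0,A_1,A_2$ be rational polynomials in $v=(v_1,\ldots,v_k)$, where $k\ge2$, with $A_1$ and $A_2$ coprime. Then $u_1A_1(v)+u_2A_2(v)+A_0(v)$ satisfies strong approximation.
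\end{lem}

\begin{proof}
The polynomial is absolutely irreducible, so we may assume that $A_1,A_2$ do not both vanish at the given local zeros for $p\in S$. Take an $S$-integral $v'$ close to their $v$-components, and let $T$ be the finite set of primes outside $S$ dividing both $A_1(v')$ and $A_2(v')$. The set $A_1=A_2=0$ has codimension at least two. Hence there is an integer vector $d$ such that the line $v'+\lambda d$ misses this set over $\Qb$, and $v'+d$ misses it modulo each prime in $T$. Only the primes in some finite set $T'$ can divide both $A_1(v'+\lambda d)$ and $A_2(v'+\lambda d)$ for $\lambda\in\Z$. Choose $\lambda\equiv1$ modulo the primes in $T$, and highly divisible by the other primes in $S\cup T'$. For $v=v'+\lambda d$ no prime outside $S$ divides both $A_1(v)$ and $A_2(v)$. The resulting linear equation in $u_1,u_2$ then has local solutions in the box at every prime, and hence a rational solution in the box.
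\end{proof}

\section{Cubic polynomials with a double point}

The linear sections mentioned in the introduction will be of the following shape.

\begin{lem}\label{node}
Let $q$ and $c$ be a rational quadratic form and a rational cubic form in the variables $v=(t,w)$, where $t$ is a scalar. Suppose that $\rank q\ge5$, that
\[
c(v)=tH(w)+c_1(w)
\]
with $H$ indefinite and of rank at least $5$, and that the restriction of $c$ to every rational hyperplane has order at least $4$. Then $q+c$ is absolutely irreducible and satisfies strong approximation.
\end{lem}

\begin{proof}
If $\Theta$ is a rational quadratic form of rank at least $5$, the coordinate ring $R_\Theta$ of the cone $\Theta=0$ over $\Qb$ has unique factorization \cite[Exercise II.6.5]{Har}. Suppose that a rational cubic form equals $\lambda\Theta+\mu_1\mu_2\mu_3$, with linear forms $\lambda,\mu_i$ over $\Qb$. Then $\mu_1\mu_2\mu_3$ is equal in $R_\Theta$ to each of its conjugates. By unique factorization it is equal to them as a polynomial, and so $\lambda$ is rational. Applying our hypothesis to the hyperplanes $\lambda=0$ and $t+\lambda=0$ respectively, we see that $c$ is not a product of three linear forms in $R_q$, and that $c_1$ is not such a product in $R_H$. In particular neither is zero in these rings, so that $q+c$ is absolutely irreducible.

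We first show that $c-d$ satisfies strong approximation for every $d\in\Q^*$. We may assume that the given local zeros $(t_p,w_p)$ have $H(w_p)\ne0$. Since $c_1$ is not a cube in the field of fractions of $R_H$, the variety $H(w)=0$, $c_1(w)=d$ is geometrically irreducible. Thus for every prime $\ell\notin S$ it has a point $\overline w$ modulo $\ell$ at which $\nabla H\ne0$. By Dirichlet's theorem choose $e=e_0\ell$ close to $H(w_p)$ for all $p\in S$. Lemma \ref{quad}(i) gives an $S$-integral solution of $H(w)=e$ which is close to $w_p$ for $p\in S$, and congruent to $\overline w$ modulo $\ell$. Then $t=(d-c_1(w))/e$ is $S$-integral and close to each $t_p$, as required.

Now let non-singular zeros $v_p\in\cB_p$ of $q+c$ be given. We may assume that $c(v_p)\ne0$. In $R_q$ the form $c$ has exactly one prime factor of degree at least two, and this factor is simple. It defines a geometrically integral component of $q=c=0$ over $\Q$, of multiplicity one. Hence the system $q=c=0$ has a non-singular solution $\overline v$ modulo every $\ell\notin S$. Choose $d=d_0\ell$ close to $c(v_p)$ for all $p\in S$. The equation $c(v)=d$ has solutions close to $v_p$ for $p\in S$, and a solution over $\Z_\ell$ lifting $\overline v$. It has solutions over $\Z_p$ for all other $p$, as one sees by making $H(w)$ a unit. By the previous paragraph it has an $S$-integral solution $v$, close to $v_p$ for $p\in S$, with $\ell\mid q(v)$. Then $-q(v)v/d$ is an $S$-integral zero of $q+c$. It is close to $v_p$ for $p\in S$, because $-q(v_p)/c(v_p)=1$.
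\end{proof}

\section{The case in which $g_0$ is special}

Throughout this section $g_0$ is non-degenerate and not exceptional, and $n\ge11$. In particular $g_0$ and $g$ are absolutely irreducible. We record an elementary inequality. Suppose that $G$ is a subspace of codimension $k$, and that the linear form $t$ and the cubic form $f$ can be written in terms of the $k$ linear forms defining $G$. Then for any quadratic form $Q$ we have
\begin{equation}\label{ord}
\ord(tQ+f)\le 2k+\rank(Q|_G).
\end{equation}

\begin{lem}\label{fibre}
Let $t$ be a non-zero rational linear form, and suppose that $g$ has a non-singular zero in every $\cB_p$. Then there are infinitely many $a\in\Q$ for which the restriction $g^{(a)}$ of $g$ to the hyperplane $t=a$ has a non-singular zero in every $\cB_p$.
\end{lem}

\begin{proof}
Take coordinates $(t,y)$. For $p\in S$ we may assume that $\nabla_yg\ne0$ at the given zero $(t_p,y_p)$. Any $a$ close to $t_p$ is then acceptable at $p$. We shall take $a$ to be $S$-integral. If the restriction of $g_0$ to $t=0$ is split, Lemma \ref{lw} deals with all $p\notin S$.

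Otherwise, since $g_0$ is not exceptional, we have
\[
g_0=tQ+\kappa N_{K/\Q}(\Phi(y)),
\]
where $K$ is a cubic field and $\Phi:\Q^{n-1}\to K$ is linear. Here either $\Phi$ is surjective, or $\Phi$ has rank two and $K$ is not cyclic. Let $G$ be the rational subspace $t=\Phi=0$. By \eqref{ord} we have $\rank(Q|_G)\ge3$. Fix $v\in G$ with $Q(v)\ne0$. Along any line in the direction $v$ the polynomial $g^{(a)}$ has quadratic coefficient $(a-a_1)Q(v)$, for a certain $a_1\in\Q$. If $g^{(a)}$ is not split modulo a prime $p\notin S$, it is a product of linear polynomials whose linear parts are proportional to the conjugates of $\Phi$. It is then constant in the direction $v$, whence $p\mid a-a_1$. We may assume that $t_p\ne a_1$, and take $a=a_1+e_0\ell$, with $\ell$ any large prime in a suitable reduced residue class. Only the prime $\ell$ remains to be considered.

Suppose that $K$ is not cyclic. The maximal abelian subfield of its Galois closure is quadratic, and each coset of $A_3$ in $S_3$ contains an element with a fixed point. By Chebotarev's theorem our residue class contains infinitely many $\ell$ having a factor of degree one in $K$. For these $N_{K/\Q}(\Phi)$ is split modulo $\ell$, and Lemma \ref{lw} applies.

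Suppose finally that $\Phi$ is surjective. If $g^{(a_1)}$ is split over $\Q$, then $g^{(a)}$ is split modulo $\ell$. If not, then $g^{(a_1)}=\kappa N_{K/\Q}(\Phi(y)-\beta)$ for some $\beta\in K$, and we can write $\beta=\Phi(y_0)$. For $u\in G$ we now have $g(t,y_0+u)=(t-a_1)R(t,u)$, where $R$ is a quadratic polynomial whose quadratic part in $u$ is $Q|_G$. As this has rank at least $3$, the equation $R(a,u)=0$ has a non-singular solution over $\Z_\ell$.
\end{proof}

We say that $g_0$ is \emph{special} if its restriction to some rational hyperplane is singular at every point of a rational vector subspace of dimension $4$.

\begin{lem}\label{special}
If $g_0$ is special then $g$ satisfies strong approximation.
\end{lem}

\begin{proof}
There are rational coordinates $(x,t,y)$, with $x=(x_1,\ldots,x_4)$, in which
\[
g=\Theta_t(x)+\sum_{j=1}^4x_jQ_j(t,y)+C(t,y),\qquad \Theta_t=t\Theta'+\Theta''.
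\]
Here $\Theta',\Theta''$ are quadratic forms, $\deg Q_j\le2$ and $\deg C\le3$. Let $r$ be the maximal rank of $\Theta_a$, and call $a\in\Q$ regular if this rank is attained. If $r\ge3$ and $a$ is regular, then $g^{(a)}$ is absolutely irreducible.

Suppose first that $r=4$. By Lemma \ref{fibre} it is enough to treat $g^{(a)}$ for regular $a$. Completing the square gives
\[
g^{(a)}=\Theta_a(x+\psi(y))-R(y),\qquad R(y)=\Theta_a(\psi(y))-C(a,y),
\]
with $\deg\psi\le2$. We may therefore consider $\Theta_a(x)-R(y)$, and assume that the local zeros $(x_p,y_p)$ have $x_p\ne0$. If $y$ is $S$-integral and close to $y_p$ for $p\in S$, the equation $\Theta_a(x)=R(y)$ has solutions close to $x_p$ for $p\in S$, and non-zero solutions over $\Z_p$ for $p\notin S$. When $\Theta_a$ is indefinite we apply Lemma \ref{quad}(i). Otherwise we may take $\Theta_a$ to be positive definite. If $\deg\psi=2$, the leading form of $R$ is a non-negative quartic. If $\deg\psi<2$, then $R$ has degree three, since $t\nmid g_0$. In either case the leading form takes positive values. We can therefore make $R(y)$ as large as we wish, and apply Lemma \ref{quad}(ii).

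Now suppose that $r\le3$, and let $E$ be the span of the kernels of the forms $\Theta_a$ with $a$ regular. If $k\in\ker\Theta_a$ and $k'\in\ker\Theta_b$ with $a\ne b$, then $\Theta'(k,k')=\Theta''(k,k')=0$. By continuity this also holds for regular $a=b$. Thus $\Theta'$ and $\Theta''$ vanish on $E$.

If $\dim E=1$ then $r=3$, and we may assume that $\Theta_t$ does not involve $x_4$. Since $g_0$ is non-degenerate we have $Q_4\ne0$. Use Lemma \ref{fibre} to fix a regular $a$ with $Q_4(a,\cdot)\ne0$. We may assume that $Q_4(a,y_p)\ne0$ for $p\in S$, and we fix an $S$-integral $y$ close to each $y_p$. The equation now expresses $x_4$ as a polynomial in $x_1,x_2,x_3$. It is soluble over $\Z_p$ for $p\notin S$, because $\Theta_a$ has rank $3$ modulo $p$. The Chinese Remainder Theorem then produces a solution in the box.

If $\dim E\ge2$ there are coordinates in which $g=u_1A_1(v)+u_2A_2(v)+A_0(v)$. The quadratic parts of $A_1$ and $A_2$ are linearly independent, since $g_0$ is non-degenerate. If $A_1,A_2$ are coprime we apply Lemma \ref{lin}. Otherwise $A_i=mm_i$ with rational linear polynomials $m,m_1,m_2$, where $m_1=m_2=0$ has codimension two. For all but at most two values of $a$, the restrictions of $A_1$ and $A_2$ to $m=a$ are then coprime. The result follows from Lemmas \ref{fibre} and \ref{lin}.
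\end{proof}

\section{Tangent sections and weak approximation}\label{s:tan}

In this section $Y$ is a geometrically integral projective cubic hypersurface $f=0$ over $\Q$.

\begin{lem}\label{dense}
Suppose that $\ord(f)\ge10$, or that $\ord(f)\ge4$ and $Y^{\ns}(\Q)\ne\emptyset$. Then $Y(\Q)$ is Zariski dense in $Y$.
\end{lem}

For the proof we may assume that $f$ is non-degenerate. In the first case $Y(\Q)\ne\emptyset$ by \cite[Theorem 1.1]{BBGW}. It remains to recall that a geometrically integral cubic hypersurface of dimension at least two, which is not a cone and has a rational point, is unirational over $\Q$; see \cite[Proposition 1.3]{CTS} or \cite{Kol}.

For $x\in Y^{\ns}$ let $T_x=\{v:f(x,x,v)=0\}$ be the tangent hyperplane, and let $C_x=Y\cap T_x$ be the \emph{tangent section}. The \emph{second fundamental form} at $x$ is the quadratic form $q_x(v)=3f(x,v,v)$ on $T_x$. Its kernel $G_x$ contains $x$, and its rank is the rank of the differential of the Gauss map $x\mapsto T_x$. Let $r(Y)$ be the maximal value of this rank. We write $Y^\circ$ for the open set of $x\in Y^{\ns}$ such that $\rank q_x\ge5$ and $C_x$ is geometrically integral.

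If $w$ lies in a complement of $x$ in $T_x$, then
\begin{equation}\label{tan}
f(tx+w)=tq_x(w)+f(w).
\end{equation}
We shall repeatedly use two consequences of this for $x\in Y^\circ$. If $x$ is defined over a number field, then $C_x$ is rational over that field, so that $C_x^{\ns}$ satisfies weak approximation. If $x$ is defined over $\Q_p$, then $x$ is a limit of points of $C_x^{\ns}(\Q_p)$, because $q_x$ has a non-singular zero.

\begin{lem}\label{gauss}
\begin{enumerate}
\item[(i)] If $\rank q_x=r(Y)$, then $f|_{T_x}$ is singular at every point of $G_x$.
\item[(ii)] If $r(Y)\ge5$, the hyperplanes whose intersection with $Y$ is not geometrically integral lie in a subvariety of dimension at most one of the dual space. In particular $Y^\circ\ne\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
Both parts are classical. For (i), take $u\in T_x$ and $k\in G_x$. Move $x$ on $f=0$ with velocity $u$. Since the rank is locally constant, $k$ can be carried along in $G_x$. Differentiating $f(x,x,k)=0$ shows that $\dot k\in T_x$. Differentiating $f(x,k,k)=0$ then gives $f(u,k,k)=-2f(x,k,\dot k)=0$.

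A hyperplane as in (ii) contains a linear subvariety of codimension one in $Y$. If there were infinitely many such subvarieties they would cover $Y$, and $q_x$ would always vanish on a hyperplane of $T_x$, giving $r(Y)\le2$. So there are finitely many, and each lies in just a pencil of hyperplanes.
\end{proof}

\begin{lem}\label{real}
Let $\cN\subseteq Y^\circ(\Q_p)$ be an open set containing a rational point. Then the rational points $P\in\cN$ with $q_P$ indefinite are Zariski dense in $Y$.
\end{lem}

\begin{proof}
Let $x\in\cN$ be rational. We claim that $q_a$ is indefinite for some real point $a$ of $C_x^{\ns}$. Granting this, weak approximation shows that the points in question are Zariski dense in $C_x$. They have infinitely many different tangent hyperplanes, and the lemma follows on repeating the argument at each of them.

If $q_x$ is indefinite we can take $a$ close to $x$. Otherwise restrict $w$ in \eqref{tan} to a general real subspace of dimension three. On this subspace $q_x$ is definite and does not divide $f$, and we may take $q_x=\pm|w|^2$. Put $\phi=f/q_x$. At the point $a=w-\phi(w)x$ of $C_x^{\ns}$, the Hessian of $\phi$ is a non-zero multiple of a restriction of $q_a$. Suppose that this Hessian is never indefinite. It is an odd function of $w$, so it must vanish at infinitely many points of the unit sphere, and hence along an arc. On this arc $\nabla\phi$ is a constant linear form $\lambda$, and $\phi=\lambda$ by Euler's identity. The non-zero ternary cubic $f-\lambda q_x$ therefore has infinitely many triple points, and is a multiple of a cube. After a rotation we have $\phi=\lambda+\kappa w_1^3/|w|^2$ with $\kappa\ne0$. At $(1,1,0)$ the second derivatives of $\phi$ with respect to $w_2$ and $w_3$ are $\kappa/2$ and $-\kappa/2$, which is a contradiction.
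\end{proof}

Let $S$ now be any finite set of primes, and let $\Gamma$ be the closure of $Y^{\ns}(\Q)$ in $\prod_{p\in S}Y^{\ns}(\Q_p)$. The point of the next lemma is that $(x_p)$ is not assumed to belong to $\Gamma$.

\begin{lem}\label{transfer}
Suppose that $Y^\circ\ne\emptyset$ and that $Y(\Q)$ is Zariski dense. Let $a=(a_p)\in\Gamma$, and let $b=(b_p)$. Suppose that for each $p\in S$ either $a_p=b_p$, or $a_p,b_p\in C_{x_p}^{\ns}(\Q_p)$ for some $x_p\in Y^\circ(\Q_p)$. Then $b\in\Gamma$.
\end{lem}

\begin{proof}
Call $u,v\in Y$ \emph{transversal} if $f(u,u,v)f(u,v,v)\ne0$. The line joining them then meets $Y$ in three distinct non-singular points $u$, $v$ and $u\circ v$. For $u\in Y^{\ns}$ the points transversal to $u$ form a dense open set, on which $v\mapsto u\circ v$ is an involution. By continuity, if $u,v\in\Gamma$ are transversal at each prime then $u\circ v\in\Gamma$.

When $a_p=b_p$ choose any $x_p\in Y^\circ(\Q_p)$. Take $P\in Y(\Q)$ transversal to every $x_p$ and $a_p$, and such that each $x_p'=P\circ x_p$ lies in $Y^\circ$ and is transversal to $a_p$ and $b_p$. Choose $y_p\in C^{\ns}_{x_p'}(\Q_p)$ close to $x'_p$. If $a_p\ne b_p$ put $u_p=a_p$ and $v_p=b_p$. If $a_p=b_p$ let $u_p=v_p$ be a point of $C^{\ns}_{x_p}(\Q_p)$ close to $x_p$, so that $u_p\circ y_p$ is close to $P$. In both cases
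\[
b_p=\big(a_p\circ(u_p\circ y_p)\big)\circ(v_p\circ y_p),
\]
and all the pairs involved are transversal. It therefore suffices to show that $u\circ y$ and $v\circ y$ lie in $\Gamma$.

Take a rational line through $P$ which is very close to the line $Px_p$ for each $p\in S$. Its residual intersection with $Y$ is a point $\xi\in Y^\circ(K)$, where $K$ is a quadratic field or $\Q\times\Q$. For $p\in S$ we have $K\otimes\Q_p=\Q_p\times\Q_p$, and the two images of $\xi$ are close to $x_p$ and $x'_p$. Weak approximation on $C_\xi^{\ns}$ gives a $K$-point $\eta$ whose two images are close to $u_p$ and $y_p$. If $\overline\eta$ is its conjugate, then $\eta\circ\overline\eta$ is rational and close to $u_p\circ y_p$ for every $p\in S$. Hence $u\circ y\in\Gamma$, and similarly $v\circ y\in\Gamma$.
\end{proof}

\begin{lem}\label{wa}
If $\ord(f)\ge11$ and $r(Y)\ge5$, then $\Gamma=\prod_{p\in S}Y^{\ns}(\Q_p)$.
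\end{lem}

\begin{proof}
We may assume that $f$ is non-degenerate. Take $x_p\in Y^\circ(\Q_p)$, with open neighbourhoods $\cN_p\subseteq Y^\circ(\Q_p)$. We must show that $\Gamma$ meets $\prod\cN_p$. Let $S_2$ be the set of $p\in S$ for which $Y$ contains a line $\cL_p$ through $x_p$ defined over $\Q_p$, and put $S_1=S\setminus S_2$.

For $p\in S_1$ let $\cE_p$ be the interior, in $Y(\Q_p)$, of
\[
\cN_p\cup\bigcup_{x\in\cN_p}C_x^{\ns}(\Q_p).
\]
We claim that $C_{x_p}(\Q_p)\subseteq\cE_p$. Indeed, if $a\in C_{x_p}(\Q_p)$ and $a\ne x_p$, then $f(x_p,a,a)\ne0$, since the line $x_pa$ is not contained in $Y$. The function $x\mapsto f(x,x,a)$ thus has a non-zero derivative at $x_p$ in the tangent direction $a$. So for each $a'\in Y(\Q_p)$ close to $a$ there is an $x\in\cN_p$ with $f(x,x,a')=0$ and $f(x,a',a')\ne0$. Then $a'\in C_x^{\ns}$, which proves the claim.

For $p\in S_1$ the section $C_{x_p}$ is not a cone, since otherwise it would contain a $\Q_p$-line through $x_p$. Suppose that $S_1\ne\emptyset$, and let $\Pi$ be a rational hyperplane close to $T_{x_p}$ for all $p\in S_1$. Then $Y\cap\Pi$ is geometrically integral and not a cone, and by compactness its $\Q_p$-points lie in $\cE_p$. Its rational points are Zariski dense, by Lemma \ref{dense}. On varying $\Pi$ we see that the rational points lying in $\cE_p$ for all $p\in S_1$ are Zariski dense in $Y$. By Lemma \ref{dense} this is also true if $S_1=\emptyset$.

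As $f$ is non-degenerate, no point lies on every tangent hyperplane of $Y$. We may therefore choose one of these rational points $P\in Y^\circ$ such that, for each $p\in S_2$, the hyperplane $T_P$ meets $\cL_p$ in a single point $a_p$, which lies in $Y^\circ$. Then $a_p\in C_P^{\ns}$. Moreover $C^{\ns}_{a_p}(\Q_p)$ meets $\cN_p$, since either $x_p\in C_{a_p}^{\ns}$ or $C_{a_p}=C_{x_p}$. Weak approximation on $C_P^{\ns}$ gives $P'\in Y^\circ(\Q)$ lying in $\cE_p$ for $p\in S_1$, and close to $a_p$ for $p\in S_2$. Weak approximation on $C_{P'}^{\ns}$ then gives a rational point lying in $\cE_p$ for $p\in S_1$, and in $\cN_p$ for $p\in S_2$. An application of Lemma \ref{transfer} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t3}}

Suppose first that $g_0$ is not exceptional. We may assume that $g_0$ is non-degenerate. Indeed, choose coordinates in which $g_0$ involves only $\ord(g_0)$ variables. For $p\in S$ move the local zeros so that the gradient of $g$ in these variables is non-zero, and give the remaining variables $S$-integral values close to their local values. The resulting polynomial still has non-singular zeros in the box, by Lemma \ref{lw}.

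In view of Lemma \ref{special} we assume from now on that $g$ has integer coefficients, that $n\ge11$, and that $g_0$ is non-degenerate and not special.

\begin{lem}\label{four}
The restriction of $g_0$ to any hyperplane over $\Qb$ has order at least $4$. The same is true over $\F_p$ for all large $p$.
\end{lem}

\begin{proof}
Suppose that $g_0$ has order at most $3$ on each of two distinct hyperplanes $\xi=0$ and $\xi'=0$. The vertices $G,G'$ of the restrictions have dimension at least $n-4$. For $v\in G\cap G'$ the quadratic form $g_0(v,\cdot,\cdot)$ is a multiple of $\xi\xi'$. Since $g_0$ is non-degenerate we obtain $n-8\le\dim(G\cap G')\le1$, which is false. A hyperplane on which the order is at most $3$ would therefore be unique, and hence rational, making $g_0$ special. The statement modulo $p$ follows by elimination theory.
\end{proof}

Let $F(x_0,x)=x_0^3g(x/x_0)$, and let $X\subset\PP^n$ be the hypersurface $F=0$. Let $D$ be its section by $x_0=0$, defined by $g_0=0$, and put $U=X\setminus D$. The symbols $T_z$, $C_z$ and $q_z$ will now refer to $X$. When $T_z$ is not the hyperplane $x_0=0$ we set
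\[
V_z=T_z\cap\{x_0=0\},\qquad D_z=D\cap V_z.
\]
If $z\in D^{\ns}$, then $D_z$ is the tangent section of $D$ at $z$, and the second fundamental form of $D$ is the restriction of $q_z$ to $V_z$.

By Lemma \ref{dense} the rank $r(D)$ is attained at a rational point. The kernel there has dimension $n-1-r(D)$. Since $g_0$ is not special, Lemma \ref{gauss}(i) gives
\[
r(X)\ge r(D)\ge n-4\ge7.
\]
We distinguish two cases. In \emph{Case A} we have $r(D)=n-2$. In \emph{Case B} we have $r(D)<n-2$. Lemma \ref{gauss}(i) then provides a rational line $\cL\subset D$ through a point of $D^{\ns}$, which we fix.

Let $D^*$ be the set of $z\in D^\circ$ at which the rank $r(D)$ is attained and for which, in Case B,
\begin{equation}\label{line}
T_z\cap\cL\ \text{ is a single point, lying in }D^{\ns}.
\end{equation}
This is a dense open subset of $D$, since no point lies on all the tangent hyperplanes of $D$. Let $X^*$ be the set of $z\in X^{\ns}$ with the following properties:
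\begin{itemize}
\item $\rank q_z\ge7$;
\item $D_z$ is a geometrically integral divisor on $D$ which meets $D^*$;
\item $D_z$ is not a cone in Case A, and \eqref{line} holds in Case B.
\end{itemize}
These conditions are open. They hold on $D^*$, where in Case A we use the fact that the form \eqref{tan} is non-degenerate if its quadratic coefficient is. For $z\in X^*$ the section $C_z$ is geometrically integral, and $r(D_z)\ge r(D)-2\ge5$. If $z$ is also rational, then $D_z(\Q)$ is Zariski dense in $D_z$, by Lemmas \ref{dense} and \ref{four}. Here we use $n-1\ge10$ in Case A, and the non-singular point $T_z\cap\cL$ in Case B.

For $z\in U\cap X^*$ and $P\in D_z^\circ$ we define
\[
V_{z,P}=\{v\in V_z:g_0(P,P,v)=0\},\qquad \Lambda_{z,P}=\langle z\rangle\oplus V_{z,P}.
\]
If $z$ is normalized by $x_0=1$, the affine part of $X\cap\Lambda_{z,P}$ has the equation
\begin{equation}\label{sec}
g(z+v)=q_z(v)+g_0(v)=0,\qquad v\in V_{z,P}.
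\end{equation}
On $V_{z,P}$ the form $q_z$ has rank at least $5$. Moreover $g_0$ has the shape $tH+c_1$, where $H$ is the second fundamental form of $D_z$ at $P$. The next result supplies the last hypothesis of Lemma \ref{node}.

\begin{lem}\label{generic}
There is a dense open set $U^*\subseteq U\cap X^*$ with the following property. If $z\in U^*(\Q)$, then for all rational $P$ in a dense open subset of $D_z^\circ$, the restriction of $g_0$ to every rational hyperplane of $V_{z,P}$ has order at least $4$.
\end{lem}

\begin{proof}
The pairs $(z,P)$ with $z\in U\cap X^*$ and $P\in D_z^\circ$ form an irreducible variety $M$, which is smooth over $U\cap X^*$. It is enough to show that the rational pairs for which the conclusion fails are not Zariski dense in $M$, since we can then take $U^*$ to be the image of the complement of their closure.

Suppose that they are dense. For each such pair choose a rational hyperplane $\Pi\subset V_{z,P}$, and a rational subspace $G$ of codimension $3$ in $\Pi$, contained in the vertex of $g_0|_\Pi$. Some component $M'$ of the Zariski closure of the quadruples $(z,P,\Pi,G)$ dominates $M$. Fix one of our rational quadruples at which $M'\to M$ is smooth.

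Put $\xi=\nabla g(z)$ and $\eta=\nabla g_0(P)$, and choose a rational linear form $\mu$ so that $\Pi$ is given by $\xi=\eta=\mu=0$. There are rational quadratic forms $A_1,A_2,A_3$ on $G$ with
\[
\nabla g_0(v)=A_1(v)\xi+A_2(v)\eta+A_3(v)\mu\qquad(v\in G).
\]
Move the quadruple along a complex arc in $M'$, carrying $v$ and $\mu$ with it. On differentiating $g_0(v)=\xi(v)=\eta(v)=\mu(v)=0$ we find that
\begin{equation}\label{syz}
A_1\dot\xi+A_2\dot\eta+A_3\dot\mu=0\quad\text{on }G.
\end{equation}
We shall use the following observation. If quadratic forms $A,A'$ satisfy $Al_i=A'm_i$ for $i=1,2$, with linear forms $l_i,m_i$ and with $l_1,l_2$ independent, then $A$ is a constant multiple of $A'$. This is clear if $A'=0$, and otherwise the denominator of $A/A'$ divides both $l_1$ and $l_2$.

First take $\dot z=0$, and let $\dot P=u\in V_{z,P}$ be arbitrary. Then $\dot\xi=0$, while $\dot\eta=2H(u,\cdot)$ on $V_{z,P}$. Here $H=3g_0(P,\cdot,\cdot)$ has rank at least $5$ on $V_{z,P}$, and has $P$ in its kernel. We have $P\notin G$, since otherwise $H$ would vanish on $\Pi$. Thus $G+\langle P\rangle$ has codimension $3$ in $V_{z,P}$, and the forms $\dot\eta|_G$ span a space of dimension at least $2$. It follows from \eqref{syz} that $A_2=\beta A_3$ for some $\beta\in\Q$.

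Next let $\dot z=u\in V_z$ be arbitrary. Then $\dot\xi=2q_z(u,\cdot)$ on $V_z$. Since $q_z$ has rank at least $7$ on $V_z$, and $G$ has codimension $5$ in $V_z$, the forms $\dot\xi|_G$ span a space of dimension at least $2$. Hence $A_1=\alpha A_3$ for some $\alpha\in\Q$. We conclude that the restriction of $g_0$ to the hyperplane $\alpha\xi+\beta\eta+\mu=0$ is singular along $G$. As $\dim G=n-6\ge4$, this makes $g_0$ special, contrary to our assumption.
\end{proof}

We come now to the removal of a prime from a denominator. Fix a prime $p$ and a box $\cB$ with $\cB_p=\Q_p^n$. Let $\Delta$ be the closure of $U^*(\Q)\cap\cB$ in $X(\Q_p)$.

\begin{lem}\label{move}
Let $z\in U^*(\Q)\cap\cB$, and let $w\in D_z^\circ(\Q_p)$ be a limit of rational points of $D_z$. Then $\Delta$ contains every non-singular $\Q_p$-point of $X\cap\Lambda_{z,w}$.
\end{lem}

\begin{proof}
By Lemmas \ref{real} and \ref{generic}, the point $w$ is a limit of rational points $P\in D_z^\circ$ for which \eqref{sec} satisfies all the hypotheses of Lemma \ref{node}. Fix such a $P$. For each prime $\ell$ the equation \eqref{sec} has non-singular solutions over $\Q_\ell$ arbitrarily close to $v=0$, since its quadratic part has rank at least $5$. These give points of $\cB_\ell$. At $p$ we may prescribe any non-singular point lying in $U^*$. Such points are dense in $(X\cap\Lambda_{z,P})^{\ns}(\Q_p)$, because the section is geometrically integral and contains $z$. Lemma \ref{node} therefore shows that $\Delta$ contains $(X\cap\Lambda_{z,P})^{\ns}(\Q_p)$. We now let $P$ tend to $w$.
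\end{proof}

\begin{lem}\label{limit}
If $z_0\in\Delta\cap D^*$, then $C_{z_0}^{\ns}(\Q_p)\subseteq\Delta$.
\end{lem}

\begin{proof}
Take $z_j\in U^*(\Q)\cap\cB$ tending to $z_0$, and represent these points by a convergent sequence of vectors over $\Q_p$. Let $W$ be a complement of $z_0$ in $T_{z_0}$, and choose linear maps $\iota_j:W\to T_{z_j}$ tending to the inclusion. At the point $tz_j+\iota_jw$ of $T_{z_j}$ we have
\[
F=tq_j(w)+c_j(w),\qquad x_0=\ve_jt+\lambda_j(w).
\]
Here $0\ne\ve_j\to0$, and $q_j,c_j,\lambda_j$ tend to the corresponding forms $q,c,\lambda$ for $z_0$. The restriction of $q$ to the hyperplane $W_0=\{\lambda=0\}$ has rank $r(D)\ge7$. Projection from $z_j$ identifies $V_{z_j}$ with $W$, and $D_{z_j}$ with the hypersurface
\[
f_j:=\lambda_jq_j-\ve_jc_j=0.
\]
Thus $f_j\to\lambda q$. In these coordinates $\Lambda_{z_j,w}$ consists of the pairs $(t,v)$ with $f_j(w,w,v)=0$.

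We claim that, after passing to a subsequence, there are $y_j\in W$ representing points of $D_{z_j}^{\ns}(\Q)$ such that
\begin{equation}\label{y}
y_j\to y\in W_0,\qquad q(y,\cdot)|_{W_0}\ne0.
\end{equation}
In Case B we use the points $T_{z_j}\cap\cL$. They tend to $T_{z_0}\cap\cL$, which is a non-singular point of $D_{z_0}$. By Lemma \ref{gauss}(i) it is not in the kernel of the second fundamental form of $D$ at $z_0$, and \eqref{y} follows. In Case A the form $q|_{W_0}$ is non-degenerate, so we only need a non-zero limit in $W_0$. Start with any points of $D_{z_j}^\circ(\Q)$. We may assume that they converge in $\PP(W)$, and that their tangent hyperplanes converge to $\nu=0$, say. If the limit point is not in $W_0$, then $\nu$ and $\lambda$ are independent. Choose $y$ with $\lambda(y)=\nu(y)=0$ and $q(y)\ne0$. This is a non-singular solution of $\lambda q=\nu=0$, and hence a limit of non-singular $\Q_p$-points on the tangent sections at our initial points. By weak approximation these may be taken to be rational, and the claim is proved.

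Passing to a further subsequence, we may suppose that the tangent hyperplanes of $f_j=0$ at the points $y_j$ converge to a hyperplane $\nu'=0$. By \eqref{y}, a general $u\in W$ has the following properties: $q(u)\ne0$, the form $q$ is non-degenerate on the plane $\langle u,y\rangle$, and $q(u,\cdot)$, $q(y,\cdot)$, $\lambda$ are linearly independent. Fix such a $u$, and let $W'$ be the orthogonal complement of $\langle u,y\rangle$ with respect to $q$. Then $\rank(q|_{W'})\ge5$ and $\lambda|_{W'}\ne0$. Hence $q|_{W'}$ has a non-singular zero $w$ with $\lambda(w)\ne0$, and with $q(w,\cdot)$ not proportional to $\nu'$.

The forms $q(w,\cdot)$ and $q(y,\cdot)$ are independent, since only the second vanishes on $W'$. Thus $w$ is a non-singular solution of $\lambda(v)q(v)=\lambda(v)q(y,v)=0$. This system is the limit of the systems
\begin{equation}\label{sys}
f_j(v)=f_j(v,v,y_j)=0,
\end{equation}
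which therefore have non-singular solutions $w_j\to w$. For large $j$ the second fundamental form of $f_j=0$ at $w_j$ has rank at least $\rank q-2\ge5$. The Gauss map then has rank at least $4$ on the solutions of \eqref{sys} near $w_j$. By Lemma \ref{gauss}(ii) we may therefore take $w_j\in D_{z_j}^\circ$.

The tangent hyperplanes at $w_j$ tend to $q(w,\cdot)=0$, and so differ from those at $y_j$ for large $j$. Hence the rational point $y_j$ is a non-singular point of the tangent section of $D_{z_j}$ at $w_j$. We apply Lemma \ref{transfer} to $D_{z_j}$, with $S=\{p\}$. It shows that every non-singular $\Q_p$-point of this tangent section is a limit of rational points of $D_{z_j}$. The same is then true of $w_j$ itself. By Lemma \ref{move}, the set $\Delta$ contains all non-singular $\Q_p$-points of $X\cap\Lambda_{z_j,w_j}$. These sections tend to
\[
tq(v)+c(v)=0,\qquad q(w,v)=0,
\]
on which $(t,v)=(-c(u)/q(u),u)$ is a non-singular point. This point therefore lies in $\Delta$. As $u$ varies we obtain a dense subset of $C_{z_0}^{\ns}(\Q_p)$, and the lemma follows.
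\end{proof}

\begin{lem}\label{clear}
There is a constant $p_0$, depending only on $g$, with the following property. If $p\ge p_0$ and $U^*(\Q)\cap\cB$ is non-empty, then $U^*(\Q)\cap\cB$ contains a point of $\Z_p^n$.
\end{lem}

\begin{proof}
Take $z\in U^*(\Q)\cap\cB$ and $P\in D_z^\circ(\Q)\cap D^*$. Let $z_0$ be a non-singular $\Q_p$-point of $D\cap V_{z,P}$ close to $P$. Then $z_0\in D^*$, and $z_0\in\Delta$ by Lemma \ref{move}.

Let $p$ be large enough for Lemmas \ref{lw} and \ref{four} to apply. The restriction of $g_0$ to $V_{z_0}\cap\Z_p^n$ then has a non-singular zero modulo $p$. This lifts to a vector $z_1\in\Z_p^n$ representing a non-singular point of $D_{z_0}$, with $p\nmid\nabla g_0(z_1)$. We may take $z_1\in D^*$, and Lemma \ref{limit} gives $z_1\in\Delta$.

The affine part of $T_{z_1}$ is given by $\nabla g_0(z_1)\cdot x+g_1(z_1)=0$, where $g_1$ is the quadratic part of $g$. Its points in $\Z_p^n$ are therefore parametrized by $\Z_p^{n-1}$. A second application of Lemmas \ref{lw} and \ref{four} shows that $C_{z_1}^{\ns}$ has a point in $\Z_p^n$. This point lies in $\Delta$ by Lemma \ref{limit}, and the result follows since $\Z_p^n$ is open.
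\end{proof}

We can now prove the first part of Theorem \ref{t3}. Let $\cB$ be any box such that $g$ has a non-singular zero in each $\cB_p$, and include in $S$ all primes below $p_0$. We may take the local zeros to lie in $U^*$. Lemma \ref{wa}, applied to $X$, gives $z\in U^*(\Q)$ lying in $\cB_p$ for every $p\in S$. Let $T$ be the finite set of primes for which $z\notin\cB_p$. If $p\in T$, we apply Lemma \ref{clear} to the box obtained from $\cB$ by replacing $\cB_\ell$ by $\Q_\ell^n$ for all $\ell\in T$. This produces a point of $U^*(\Q)$ for which the corresponding set is contained in $T\setminus\{p\}$. After finitely many steps we reach a rational zero in $\cB$.

For the second part, let $g_0$ be given by \eqref{exc}, and consider
\[
g^*=LQ+\kappa N_{K/\Q}(L_1+\theta L_2+\theta^2).
\]
By \eqref{ord}, the form $Q$ has rank at least $5$ on the subspace $L=L_1=L_2=0$. Restricting to a coset of this subspace, we see that $g^*$ has non-singular zeros over $\Q_p$ with any prescribed non-zero value of $L$, and non-singular zeros over $\Z_p$ for all large $p$.

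Let $\chi_p:\Q_p^*\to\mathrm{Gal}(K/\Q)$ be the local reciprocity map. Every rational zero $x$ of $g^*$ has $L(x)\ne0$, and so $\prod_p\chi_p(L(x))=1$. Let $S$ be a large finite set containing an inert prime. If $x$ is $S$-integral, then $\chi_p(L(x))=1$ for all $p\notin S$. This is trivial when $p$ splits. When $p$ is inert, the number $L_1(x)+\theta L_2(x)+\theta^2$ is a unit at $p$, and hence so is $L(x)$.

Now choose non-singular zeros $x_p$ for $p\in S$, with $L(x_p)\ne0$ and $\prod_{p\in S}\chi_p(L(x_p))\ne1$. Let $m$ be a product of high powers of the primes in $S$, and let $b$ be an $S$-integral vector with $x_p\in b+m\Z_p^n$ for all $p\in S$. Then $g^*(b+mx)$ has a non-singular zero over every $\Z_p$, but no integer zero. On clearing denominators we complete the proof of Theorem \ref{t3}.

\section{Proof of Theorems \ref{t1} and \ref{t2}: the Congruence Condition}

By compactness, the Congruence Condition gives a zero of $g$ over every $\Z_p$. It remains to find non-singular ones. The first part of the following argument is essentially that of Davenport and Lewis \cite[\S2]{DL}.

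\begin{lem}\label{local}
Let $g_0$ be a non-degenerate, absolutely irreducible, rational cubic form in $n\ge11$ variables. Suppose that a polynomial $g$ over $\Q_p$ with cubic part $g_0$ has a zero in $\Z_p^n$, but no non-singular zero in $\Z_p^n$. Then $s(g_0)\ge n-5$, $n\le14$ and $h(g_0)\le4$.
\end{lem}

\begin{proof}
If $x\in\Z_p^n$ is a zero, then $g(x+v)=q(v)+g_0(v)$ for a quadratic form $q$. Since $g_0$ has non-singular zeros, by Lemma \ref{dense}, we have $q\ne0$. On letting $\ve\to0$ in $\ve^{-2}g(x+\ve v)$, we see that $q$ has no non-singular zero. Thus there are coordinates $v=(y,w)$ in which $q=q(y)$ is anisotropic in $k$ variables, with $1\le k\le4$. We have
\[
\ve^{-6}g\big(x+(\ve^3y,\ve^2w)\big)\to q(y)+g_0(0,w),
\]
and the limit has a non-singular zero unless $g_0(0,w)$ vanishes identically. It must therefore vanish identically, so that every point $x+(0,w)$ is a zero of $g$. For small $w$ these zeros are singular. Hence $g_0$ is singular along the subspace $A=\{y=0\}$, and $s(g_0)\ge n-5$.

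The map $v\mapsto g_0(v,\cdot,\cdot)$ embeds $A$ in the space of quadratic forms in $y$. Thus $n-k\le k(k+1)/2$, whence $k=4$ and $n\le14$. If $A$ is the only subspace of codimension $4$ over $\overline{\Q}_p$ along which $g_0$ is singular, then it is rational, and $h(g_0)\le4$.

Suppose that $A'$ is another such subspace. Let $E$ be the space of linear forms vanishing on $A+A'$, and put $j=\dim E\le3$. The same map embeds $A\cap A'$ in $\mathrm{Sym}^2E$, so that $n-8+j\le j(j+1)/2$. This forces $n=11$ and $j=3$, and the embedding is onto. Note also that $g_0$ vanishes on $A+A'$. We claim that $E$ consists precisely of the linear forms $l$ such that $l^2=g_0(v,\cdot,\cdot)$ for some $v$. Every $l\in E$ has this property. Conversely, given such $l$ and $v$, we have $l(w)l=g_0(w,v,\cdot)\in E$ for all $w\in A\cap A'$. If $l\notin E$ these forms all vanish, which means that $v\in A+A'$. Then $l^2$ vanishes on $A+A'$, a contradiction. The claim shows that $E$ is defined over $\Q$, and hence $h(g_0)\le3$.
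\end{proof}

An exceptional form \eqref{exc} vanishes on $L=L_1=L_2=0$, and is singular on $L=L_1=L_2=Q=0$. It therefore has $h\le3$ and $s\ge n-5$. Moreover $h(g_0)\ge10$ implies that $\ord(g_0)\ge11$, since $h(g_0)\le\ord(g_0)$ and a form in ten variables has a non-trivial rational zero \cite{BBGW}. Under the hypotheses of either Theorem \ref{t1} or Theorem \ref{t2}, then, $g_0$ has order at least $11$ and is not exceptional.

Make a unimodular change of variables so that $g_0$ involves only $\ord(g_0)$ of them, and fix the others at their values in a given zero over $\Z_p$. Lemma \ref{local} shows that in every case $g$ has a non-singular zero in $\Z_p^n$. Theorem \ref{t3}, applied to the box $\prod_p\Z_p^n$, now gives an integer solution. By shrinking one factor of the box we can avoid any given proper subvariety of the hypersurface $g=0$. The integer solutions are therefore Zariski dense in it, and Theorems \ref{t1} and \ref{t2} follow.

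\end{document}
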